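\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[subsection]{Definition}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{const}[subsection]{Construction}
\newtheorem{quest}[subsection]{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
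\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\ord}{ord}

\title{On strong approximation for log Fano varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integral points over the function field of a curve over an algebraically
closed field $k$ of characteristic zero. Our main result says that, for the
complement of a smooth ample rationally connected divisor, strong approximation off
a nonempty set of places is equivalent to weak approximation. In particular, strong
approximation holds for the complement of every smooth hypersurface of degree
$d\leq n$ in $\P^n$, and this bound is sharp. As an application, a nonsingular form
of degree $d$ over $k[t]$ in more than $d$ variables represents a nonzero polynomial
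as soon as it does so everywhere locally.
\end{abstract}

\maketitle

\section{Introduction}

Rational curves govern the arithmetic of varieties over function fields. Let $k$ be
an algebraically closed field of characteristic zero, let $B$ be a smooth projective
connected curve over $k$, and set $F:=k(B)$. Graber, Harris, and Starr \cite{GHS}
showed that every smooth projective rationally connected variety over $F$ has a
rational point. Hassett and Tschinkel \cite{HT06} proved that it satisfies weak
approximation at the places of good reduction, and they conjectured the same at all
places.

The logarithmic counterpart concerns integral points. For $b\in B(k)$, write
$\cO_b=k[[t_b]]$ for the completed local ring and $F_b$ for its fraction field. Let
$U$ be a smooth variety over $F$, and let $S\subset B(k)$ be finite. One says that
$U$ satisfies \emph{weak approximation off $S$} if $U(F)$ is dense in
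$\prod_{b\notin S}U(F_b)$. It satisfies \emph{strong approximation off $S$} if $U(F)$
is dense in the adelic space $U(\mathbf{A}^S)$, which is the restricted product with
respect to the sets of $\cO_b$-points of a model. The work of Hassett--Tschinkel
\cite{HT08} and Chen--Zhu \cite{CZ18}, \cite{CZ19} raises the question whether strong
approximation off a nonempty $S$ holds for log rationally connected varieties. The
basic examples are the complements $U=X-D$, where $X$ is smooth projective, $D$ is a
smooth ample divisor, and $-(K_X+D)$ is ample.

For such log Fano varieties, Hassett and Tschinkel \cite{HT08} proved that integral
points are Zariski dense after removing an explicit finite set of places that depends
on the model. Strong approximation is known for homogeneous spaces of semisimple
groups by Colliot-Th\'el\`ene \cite{CT}, and for affine complete intersections of low
degree by Chen and Zhu \cite{CZ18}. The method of \cite{CZ18} needs spaces of affine
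lines on $U$ to be rationally connected. For a hypersurface of degree $d$ in $\P^n$,
this requires $n$ to be at least of the order of $d^2$, whereas the log Fano
condition is linear in $d$.

In this paper we treat the whole log Fano range. Our main results are as follows.

\begin{thm}[See Theorem \ref{sweep}]\label{intro.1}
Let $X$ be a smooth projective geometrically connected variety of dimension at least
$2$ over $F$. Let $D\subset X$ be a smooth ample divisor that is geometrically
rationally connected, and set $U:=X-D$. Let $S\subset B(k)$ be finite and nonempty.
Then $U(F)$ has the same closure in $U(\mathbf{A}^S)$ for the adelic topology and for
the product topology. In particular, $U$ satisfies strong approximation off $S$ if
and only if $X$ satisfies weak approximation off $S$.
\end{thm}

If $-(K_X+D)$ is ample, then $D$ is Fano and hence rationally connected
\cite[V.2.13]{Kol}. Note that $S$ may be a single point, and that nothing is assumed
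about the degenerations of $X$ and $D$. The known cases of weak approximation give
the following unconditional statements.

\begin{thm}\label{intro.2}
In the situation of Theorem \ref{intro.1}, the variety $U$ satisfies strong
approximation off $S$ in each of the following cases.
\begin{enumerate}
\item $X$ is rational over $F$. This includes $X=\P^n$ with $D$ any smooth
hypersurface of degree $d\leq n$.
\item $X$ has good reduction at every place outside $S$.
\item $k=\C$, the variety $X$ is a cubic hypersurface of dimension at least $3$, and
$D$ is a hyperplane section.
\item $k=\C$, and $X$ becomes constant over a finite extension of $F$.
\end{enumerate}
\end{thm}

Part (1) settles the question for complements of smooth hypersurfaces, since strong
approximation can fail in every degree $d>n$, see Remark \ref{sharp}. It also yields
an integral version of Tsen's theorem, with the same bound on the number of variables.

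\begin{thm}\label{intro.3}
Let $f\in k[t][x_1,\ldots,x_n]$ be a form of degree $d$ with $2\leq d<n$ that defines
a smooth hypersurface over $k(t)$, and let $c\in k[t]$ be nonzero. If the equation
\[
f(x_1,\ldots,x_n)=c
\]
has a solution in $k[[t-b]]$ for every $b\in k$, then it has a solution in $k[t]$.
\end{thm}

\begin{rmk}[On the hypotheses]
Weak approximation is necessary for strong approximation. We do not prove the
conjecture of \cite{HT06} at places of bad reduction, so for a general $X$ our result
is a reduction to that conjecture. We also do not treat boundaries that are singular
or not ample, see Question \ref{question}.
\end{rmk}

\subsection{Outline of the proofs}
Fix a point $\infty\in S$, and let $A$ be the ring of functions on $B-\{\infty\}$.
Suppose that a rational point satisfies the required conditions at finitely many
places, including all the bad ones. It meets the boundary at some other places, which
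we call its poles. We have to move these poles to $\infty$.

After attaching rational curves and smoothing, the poles move independently. Letting
them tend to $\infty$ gives a point with coordinates in $A((\eps))$, see Proposition
\ref{limit}. If it has a limit in $U$ as $\eps\to0$, then the limit is an integral
point. Otherwise the whole section falls into $D$, and we obtain a section of the
affine cone over $D$.

Deforming a section of the boundary into the interior is the method of \cite{HT08}.
The difficulty lies at the places where the section meets a degenerate fiber or the
vertex of the cone, because the deformation is locally obstructed there. Our section
is a limit of interior sections, so it comes with a solution of each local problem.
Lemma \ref{local} shows that these solutions persist under perturbations of a fixed
order. Since $D$ is rationally connected, we can make the section as free as we like
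by such a perturbation, see Proposition \ref{comb}. The local solutions then glue to
a deformation of bounded degree. The idea of gluing a local degeneration into a
sufficiently free section appears in the work of Roth and Starr \cite{RS} on weak
approximation.

\section{Combs with a prescribed line bundle}

Throughout this section, $\cV$ is a smooth projective connected variety over $k$ with
a surjective morphism to $B$, whose generic fiber $V$ is geometrically connected of
dimension $l\geq1$. Sections of $\cV\to B$ correspond to points of $V(F)$, and they
lie in the locus where $\cV\to B$ is smooth.

A rational curve $\gamma$ on a smooth variety is \emph{very free} if the pullback of
the tangent bundle along $\gamma$ is ample. We use the following standard facts about
a smooth projective variety over an algebraically closed field of characteristic
zero, see \cite[II.3.14, IV.3]{Kol} and \cite{HT06}.
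\begin{enumerate}
\item[(a)] It is rationally connected if and only if it has a very free curve. In
that case, every tangent line at every point is tangent to an unramified very free
curve.
\item[(b)] In dimension at least $2$, a general deformation of a very free curve is
unramified.
\end{enumerate}

For a line bundle $\cL$, let $\At(\cL)$ be its Atiyah bundle, that is, the bundle of
invariant vector fields on the associated $\G_m$-torsor. It is an extension of the
tangent bundle by $\cO$. On the smooth locus of $\cV\to B$, we form it relative to $B$.

\begin{lem}\label{atiyah}
Let $\gamma$ be a very free curve with $\deg\gamma^*\cL\neq0$. Then
$\gamma^*\At(\cL)$ is ample.
\end{lem}
\begin{proof}
Otherwise there is a nonzero map from $\gamma^*\At(\cL)$ to a line bundle of degree
at most $0$. It is nonzero on $\cO$ because the quotient by $\cO$ is ample. Hence it
splits the extension. Pulling back the splitting along $d\gamma$ gives a connection
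on $\gamma^*\cL$. In characteristic zero this forces $\deg\gamma^*\cL=0$.
\end{proof}

Fix $\infty\in B(k)$, and let $\Delta$ be an effective divisor on $B$ whose support
contains $\infty$. For an integer $e$, we trivialize $\cO(e\infty)|_\Delta$ by
$t_\infty^{-e}$ at $\infty$ and by $1$ at the other points. The next result refines
the comb construction of \cite[\S 2]{GHS}. The Abel map in its proof is the one used
in \cite{dJHS}, with a level structure along $\Delta$.

\begin{prop}\label{comb}
Let $\tau_0$ be a section of $\cV\to B$, let $\cL$ be a line bundle on $\cV$, and let
$\cE$ be a vector bundle on an open subset containing $V$ and $\tau_0(B)$. Suppose
that there are unramified very free curves
$\gamma_1,\ldots,\gamma_l\colon\P^1_{\ol F}\to V_{\ol F}$ with $\gamma_j(0)=\tau_0$
such that
\begin{itemize}
\item their tangent lines at $0$ are defined over $F$ and linearly independent,
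\item the bundles $\gamma_j^*\cL$ and $\gamma_j^*\cE$ are ample.
\end{itemize}
Then, for arbitrarily large integers $e$, there is a section $\tau$ with the
following properties.
\begin{enumerate}
\item $\tau|_\Delta=\tau_0|_\Delta$.
\item $\tau^*\cE$ is defined, and $H^1(B,\tau^*\cE(-\Delta))=0$.
\item There is an isomorphism $\tau^*\cL\cong\tau_0^*\cL(e\infty)$ that restricts to
the identity on $\Delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Set $d_j:=\deg\gamma_j^*\cL$. The tangent line of $\gamma_j$ extends to a line
subbundle $L_j\subset\tau_0^*T_{\cV/B}$. Each $\gamma_j$ spreads out over an \'etale
$B$-scheme. Hence there is a finite set $\Theta$, containing the support of $\Delta$,
such that for $b\notin\Theta$ the fiber $\cV_b$ is smooth, lies in the domain of
$\cE$, and contains curves $\gamma_{j,b}$ through $\tau_0(b)$ with the same
properties as the $\gamma_j$. These vary algebraically with $b$, \'etale locally.

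Let $q$ be large. By Riemann--Roch and Bertini's theorem, there are
$\psi_1,\ldots,\psi_l\in H^0(B,\cO(q\infty))$ restricting to the chosen
trivialization on $\Delta$, whose divisors $Z_1,\ldots,Z_l$ are reduced, pairwise
disjoint, and disjoint from $\Theta$. Let $f\colon C\to\cV$ be the comb with handle
$\tau_0$ and with the tooth $\gamma_{j,b}$ attached at every $b\in Z_j$.

The map $f$ is unramified. Let $N_f$ be its normal bundle. By \cite[Lemma 2.6]{GHS},
the restriction of $N_f$ to a component is the sheaf of normal vector fields of that
component with at most simple poles at the nodes, in the direction of the other
branch. Thus $N_f$ is globally generated on each tooth, and $N_f|_B$ contains
$\bigoplus_jL_j(Z_j)$ as a subsheaf of full rank. For large $q$, it follows that
\[
H^1(B,N_f|_B(-\Delta-b))=0\quad\text{for all }b\in B(k).
\]
Therefore $H^1(C,N_f(-\Delta))=0$, and $N_f(-\Delta)$ is generated by global sections
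at each node. Let $H$ be the space of deformations of $f$ that agree with $\tau_0$
over $\Delta$. We conclude that $H$ is smooth at $f$, and that each node is smoothed
to first order by some tangent vector of $H$. From now on we shrink $H$ around $f$
when needed.

Let $\cC\to H$ be the universal curve, let $\rho\colon\cC\to B\times H$ be the
induced map, and write $f$ also for the universal map to $\cV$. The line bundle
$\det R\rho_*f^*\cL$ commutes with base change on $H$, and it agrees with $f^*\cL$
where $\rho$ is an isomorphism. Together with its identification along $\Delta$, it
defines a morphism
\[
\alpha\colon H\to\Pic(B,\Delta),\qquad
\alpha:=[\det R\rho_*f^*\cL\otimes\tau_0^*\cL^{-1}],
\]
to the scheme of line bundles on $B$ trivialized on $\Delta$. On a comb, a tooth of
degree $d_j$ contributes a torsion subsheaf of length $d_j$ to $\rho_*f^*\cL$. Hence
\[
\alpha(f)=[\cO(\textstyle\sum_jd_jZ_j)]=[\cO(e\infty)],\qquad e:=q\sum_jd_j,
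\]
where the second equality is given by $\prod_j\psi_j^{d_j}$.

Consider the tangent vectors of $H$ obtained by sliding the teeth over $Z_1$ along
the fixed handle. They smooth no node. On these vectors, $d\alpha$ is $d_1$ times the
connecting map
\[
H^0(B,\cO_{Z_1}(Z_1))\to H^1(B,\cO(-\Delta)),
\]
which is surjective because $H^1(B,\cO(Z_1-\Delta))=0$. So the fiber $H'$ of $\alpha$
through $f$ is smooth at $f$. Moreover, any tangent vector of $H$ can be corrected by
a sliding vector to become tangent to $H'$. Hence a general tangent vector of $H'$
smooths all the nodes.

Choose a smooth curve in $H'$ through $f$ with such a tangent vector. The total space
of the resulting family is regular, and each tooth is a $(-1)$-curve on it. The
general member is a section $\tau$ satisfying (1) and (3).

For (2) we argue as in \cite[II.7.10]{Kol}. Let $\cE'$ be the twist of
$f^*\cE(-\Delta)$ by the divisor on the total space given by the sum of the teeth.
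Its restriction to the handle is $\tau_0^*\cE(\sum_jZ_j-\Delta)$, which has no $H^1$
for large $q$. The kernel of $\cE'|_C\to\cE'|_B$ is the sum of the bundles
$\gamma_{j,b}^*\cE(-2)$, which have no $H^1$ by ampleness. Thus $H^1(C,\cE')=0$, and
(2) follows by semicontinuity.
\end{proof}

\section{Moving the poles}\label{sec:poles}

Throughout this section and the next, $X$, $D$, and $U$ are as in Theorem
\ref{intro.1}, and $n:=\dim X$. We fix $\infty\in B(k)$ and set
$B^\circ:=B-\{\infty\}=\Spec A$. For a finite set $T\subset B^\circ(k)$, we write
$B^\circ-T=\Spec A_T$.

\begin{df}
A \emph{good model} of $(X,D)$ over $A_T$ is a smooth projective $A_T$-scheme $\cX$
with an ample divisor $\cD$ that is smooth over $A_T$, whose generic fiber is $(X,D)$.
\end{df}

Good models exist for all sufficiently large $T$. We fix a finite set $T$, a good
model over $A_T$, a point $x\in U(F)$, and open neighborhoods $W_b\subset U(F_b)$ of
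$x$ for $b\in T$. By resolution of singularities, $\cX$ extends to a smooth
projective $k$-variety $\ol\cX$ over $B$. Let $\ol\cD$ be the closure of $D$ in it.

\begin{lem}\label{teeth}
There is a dense open subset $\Omega$ of the total space of $T_X$ such that every
$\ol F$-point of $\Omega$ is tangent to an unramified very free curve on $X_{\ol F}$
on which $T_X(-\log D)$ is ample. In particular, $X$ is geometrically rationally
connected.
\end{lem}
\begin{proof}
We work over $\ol F$. Let $\gamma$ be a very free curve on $D$. Since $D$ is ample,
$\gamma$ is very free on $X$. We have $T_X(-\log D)|_D\cong\At(\cO_D(D))$, so
$\gamma^*T_X(-\log D)$ is ample by Lemma \ref{atiyah}. Both properties are open, and
a general deformation of $\gamma$ in $X$ is unramified. On very free curves, the map
sending a curve to its derivative at $0$ is smooth because
$H^1(\P^1,\gamma^*T_X(-2))=0$. Hence the derivatives of the curves in question
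contain a dense open subset. Let $\Omega$ be the intersection of its finitely many
Galois conjugates.
\end{proof}

\begin{lem}\label{general}
Every dense open subset $U'\subset U$ has an $F$-point that lies in $W_b$ for all
$b\in T$.
\end{lem}
\begin{proof}
Choose a divisor $\Delta$ with support $T\cup\{\infty\}$ such that every section of
$\ol\cX$ agreeing with $x$ on $\Delta$ lies in all the $W_b$. Choose a further point
$b_0$ such that the closure of $X-U'$ does not contain $\cX_{b_0}$. Apply Proposition
\ref{comb} to the divisor $\Delta+b_0$ and the bundle $T_{\ol\cX/B}$. We obtain a
section $\tau$ agreeing with $x$ on $\Delta$ such that
$H^1(B,\tau^*T_{\ol\cX/B}(-\Delta-b_0))=0$. Hence the sections that agree with $x$ on
$\Delta$ pass through a general point of $\cX_{b_0}$.
\end{proof}

By Lemma \ref{general}, we may and do assume that $x$ lies in the image of $\Omega$.

\begin{const}\label{cone}
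Consider the finitely generated graded $A_T$-algebra
\[
R_T:=\bigoplus_{i\geq0}H^0(\cX,\cO(i\cD)),
\]
and let $s\in R_T$ be the canonical section of $\cO(\cD)$. The complement $Y^\circ$
of the vertex in $\Spec R_T$ is the $\G_m$-torsor over $\cX$ of isomorphisms
$\cO(\cD)\to\cO$. Since $\cX$ and $\cD$ are smooth over $A_T$, the morphism
$s\colon Y^\circ\to\A^1_{A_T}$ is smooth of relative dimension $n$. Its fiber over
$1$ is $\cX-\cD$. Its fiber $Y^\circ_0$ over $0$ is a $\G_m$-torsor over $\cD$.

We extend the cone over $T$ in a way that encodes the $W_b$. Let $s,h_1,h_2,\ldots$
be finitely many homogeneous generators of $R_T$ of positive degree. We regard them
also as functions on $U=\{s=1\}$. Choose $N\geq0$ such that, for $b\in T$, the set
$W_b$ contains all the points $x'$ with $h_i(x')-h_i(x)\in t_b^N\cO_b$ for every $i$.
Since $A_T$ is dense in $\prod_{b\in T}F_b$, there are $a_i,a\in A_T$ with
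$a_i-h_i(x)\in t_b^N\cO_b$ and $\ord_ba=-N$ for all $b\in T$. Let $z_1,\ldots,z_r$ be
the homogeneous elements
\[
h_i-a_is^{\deg h_i}\qquad\text{and}\qquad a\,(h_i-a_is^{\deg h_i}),
\]
and let $w_i$ be the degree of $z_i$. We set
\[
Y:=\Spec A[s,z_1,\ldots,z_r],
\]
where the algebra is formed inside $R_T$. Then $Y$ has a $\G_m$-action, and
$Y\otimes_AA_T=\Spec R_T$. By construction, we have $z_i(x)\in\cO_b$ for $b\in T$.
Conversely, a point of $Y(A)$ with $s=1$ gives a point of $(\cX-\cD)(A_T)$ that lies
in $W_b$ for all $b\in T$.
\end{const}

\begin{prop}\label{limit}
There are an integer $m\geq0$ and a point $y\in Y(A[[\eps]])$ with $s(y)=\eps^m$
whose reduction $y_0\in Y(A)$ sends the generic point of $B^\circ$ into $Y^\circ$.
\end{prop}
\begin{proof}
Let $\sigma_0$ be the section of $\ol\cX$ given by $x$. After blowing up points in
the fibers over $T\cup\{\infty\}$, we may assume that $\sigma_0$ does not meet
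$\ol\cD$ in these fibers. For $b\in T$, the rational functions $g_i:=z_i/s^{w_i}$
then have poles only along the fiber near $\sigma_0(b)$. Choose $M\geq1$ such that
all the $t_b^Mg_i$ are regular at $\sigma_0(b)$, and set
$\Delta:=M\sum_{b\in T\cup\{\infty\}}b$.

Let $H$ be the scheme of sections of $\ol\cX$ that agree with $\sigma_0$ on $\Delta$.
For a point $\sigma$ of $H$ over any field, $\sigma^*\ol\cD$ is a divisor disjoint
from $\Delta$. The functions $g_i(\sigma)$ are regular along $T$ because the
$g_i(\sigma_0)$ are. Hence they are regular on $B^\circ-\sigma^*\ol\cD$.

The fiber of $\Omega$ over $x$ contains an $F$-basis of the tangent space. So we can
apply Proposition \ref{comb} to $\cL=\cO(\ol\cD)$ and
$\cE=T_{\ol\cX/B}(-\log\ol\cD)$. It gives $\sigma\in H(k)$ with
$H^1(B,\sigma^*\cE(-\Delta))=0$. Set $E:=\sigma^*\ol\cD$ and $e:=\deg E$. The exact
sequence
\[
0\to\sigma^*\cE(-\Delta)\to\sigma^*T_{\ol\cX/B}(-\Delta)\to\cO_E(E)\to0
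\]
shows that $H$ is smooth at $\sigma$, and that the map
$\sigma'\mapsto\sigma'^*\ol\cD$ to $\Sym^eB$ is smooth there. Its image therefore
contains a dense open subset. Choose a curve in $\Sym^eB$ through $e\infty$ that
meets this subset. After a finite extension, we obtain a point $\sigma_K\in H(K)$
over $K:=k((\eps))$ whose divisor $E_K$ specializes to $e\infty$.

The ideal of the closure of $E_K$ in $A\otimes_kk[[\eps]]$ is the unit ideal modulo
$\eps$, so it generates the unit ideal of $A[[\eps]]$. It follows that
\[
g_i(\sigma_K)\in A((\eps)):=A[[\eps]][1/\eps].
\]
Now regard $\sigma_K$ as a point of $U(F((\eps)))$. It extends to $X(F[[\eps]])$ by
properness, and it lifts to a point $y\in Y^\circ(F[[\eps]])$. After scaling by a
unit, we have $s(y)=\eps^m$ for some $m\geq0$. Then
\[
z_i(y)=\eps^{mw_i}g_i(\sigma_K)\in F[[\eps]]\cap A((\eps))=A[[\eps]],
\]
so $y$ has the required properties.
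\end{proof}

The coefficients of $y$ may have poles of unbounded order at $\infty$. This is the
reason why we cannot simply give $\eps$ a nonzero value.

\section{Deformation off the boundary}

We start with a variant of the implicit function theorem of Tougeron and Elkik
\cite{Elk}. Set $\Lambda:=k[[t,\eps]]$ and $\Lambda_j:=\Lambda/\eps^j$. The point is
that the integer $\nu$ below does not depend on $j$.

\begin{lem}\label{local}
Let $Z\subset\A^r_\Lambda$ be a closed subscheme containing the zero section, and
assume that $Z[1/t]$ is smooth over $\Lambda[1/t]$ along this section. Let
$u=(u_1,\ldots,u_p)$ be linear forms over $\Lambda$ whose differentials form a basis
of the cotangent module of $Z[1/t]$ along the zero section. Then there are an integer
$\nu\geq1$ and subsets $Z_j^\flat\subset Z(\Lambda_j)$ for $j\geq1$, compatible with
reduction, with the following properties.
\begin{enumerate}
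\item $Z_j^\flat$ contains $0$, and it contains every point of $Z(\Lambda_j)$ that is
congruent modulo $t^\nu$ to one of its points.
\item The map $u\colon Z_j^\flat\to t^\nu\Lambda_j^p$ is bijective.
\end{enumerate}
In particular, the reduction maps $Z_{j+1}^\flat\to Z_j^\flat$ are surjective.
\end{lem}
\begin{proof}
Let $\xi=(\xi_1,\ldots,\xi_r)$ be the coordinates. The $u_i$ generate the cotangent
module after inverting $t$. So for some $c\geq0$ we have an identity
\[
t^c\xi=\ell(u)+Q(\xi)
\]
on $Z$, where $\ell$ is $\Lambda$-linear, and $Q$ is a tuple of polynomials over
$\Lambda$ without constant or linear terms. Set $\nu:=2c+1$ and
\[
Z_j^\flat:=\{\xi\in Z(\Lambda_j):\ \xi\in t^{c+1}\Lambda_j^r,\
u(\xi)\in t^\nu\Lambda_j^p\}.
\]
Property (1) is clear. Substituting $\xi=t^{c+1}\xi'$ and $u=t^\nu v$, and dividing
by $t^\nu$, the identity becomes
\begin{equation}\label{contraction}
\xi'=\ell(v)+t\,Q'(\xi'),
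\end{equation}
where $Q'$ again has coefficients in $\Lambda$ and no constant or linear terms. The
right-hand side is a $t$-adic contraction. Thus $v$ determines $\xi'$, which proves
the injectivity in (2).

By the same argument, \eqref{contraction} has a solution $\Phi(v)$ in the $t$-adic
completion of $\Lambda[v]$, and $\Phi(0)=0$. On the other hand, $u$ is \'etale along
the zero section of $Z[1/t]$, so it has a formal inverse with coefficients in
$\Lambda[1/t]$. This inverse also gives a solution of \eqref{contraction} without
constant term, and such a solution in $\Lambda[1/t][[v]]$ is unique. Hence
$t^{c+1}\Phi(v)$ satisfies all the equations of $Z$, and
$u(t^{c+1}\Phi(v))=t^\nu v$. Evaluating at $v\in\Lambda_j^p$ proves the surjectivity.
\end{proof}

We return to the setting of \S\ref{sec:poles}.

\begin{prop}\label{glue}
There is a point of $Y(A)$ with $s=1$.
\end{prop}
\begin{proof}
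Let $y$, $y_0$, and $m$ be as in Proposition \ref{limit}. If $m=0$, then $y_0$ is
such a point. Assume $m\geq1$. Choose a finite set $\Sigma\subset B^\circ(k)$
containing $T$ such that $y_0$ restricts to a point of $Y_0^\circ(A_\Sigma)$, and set
$\Sigma^+:=\Sigma\cup\{\infty\}$. At $b\in\Sigma^+$, we identify $\cO_b[[\eps]]$ with
$\Lambda$ by $t=t_b$. Congruences between points of $Y$ refer to the coordinates
$s,z_1,\ldots,z_r$.

\smallskip
\emph{Step 1: local conditions.}
For $b\in\Sigma$, let $Z_b\subset Y\otimes_A\Lambda$ be the subscheme $s=\eps^m$,
with coordinates centered at $y$. Over $\Lambda[1/t]$, the point $y$ avoids the
vertex. Indeed, $s(y)$ is nonzero at every prime other than $(\eps)$, and at $(\eps)$
we get the generic point of $y_0$. So $Z_b[1/t]$ is smooth along $y$. Its cotangent
module there is free because $\Lambda[1/t]$ is a principal ideal domain. Lemma
\ref{local} therefore gives subsets $G_{b,j}\subset Z_b(\Lambda_j)$.

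At $\infty$, choose $e_0\geq0$ such that the translate $t^{e_0}\cdot y_0$ under the
$\G_m$-action has coordinates in $\cO_\infty$. Let $Z_\infty$ be the base change to
$\Lambda$ of the closure of $Y_{F_\infty}$ in $\A^{r+1}_{\cO_\infty}$, with
coordinates centered at $t^{e_0}\cdot y_0$. Since $s$ is smooth on $Y^\circ$, we can
apply Lemma \ref{local} to $Z_\infty$ with $u_1=s$.

Let $\nu$ be the maximum of the integers obtained at the points of $\Sigma^+$. For an
integer $e\geq\nu$, to be chosen below, set
\[
G_{\infty,j}:=\{\xi\in Z_{\infty,j}^\flat:\ s(\xi)=t^e\eps^m\}.
\]
For every $b\in\Sigma^+$, the maps $G_{b,j+1}\to G_{b,j}$ are surjective by Lemma
\ref{local}(2). Note that $\nu$ does not depend on $e$.

\smallskip
\emph{Step 2: a free section of the cone over $D$.}
Extend $\cD$ to a smooth projective $k$-variety $\cV$ over $B$, and extend
$\cO_\cD(\cD)$ to a line bundle $\cL$ on $\cV$. The point $y_0$ is a pair
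$(\tau_0,\theta_0)$, where $\tau_0$ is a section of $\cV$, and
$\theta_0\colon\tau_0^*\cL\to\cO$ is an isomorphism over $B-\Sigma^+$.

Let $M$ be large, and set $\Delta:=M\sum_{b\in\Sigma^+}b$. The variety $D$ is
geometrically rationally connected, and $\cL$ is ample on it. By Lemma \ref{atiyah},
Proposition \ref{comb} applies with $\cE=\At(\cL)$. We obtain an integer
$e_1\geq\nu$, a section $\tau$, and an isomorphism
$\tau^*\cL\cong\tau_0^*\cL(e_1\infty)$. Let $\theta$ be its composite with
$\theta_0$, and set
\[
y_1:=(\tau,\theta)\in Y_0^\circ(A_\Sigma),\qquad e:=e_0+e_1,\qquad
\mathcal{T}:=\tau^*\At(\cL)(-\Delta).
\]
Then $H^1(B,\mathcal{T})=0$, and $\mathcal{T}$ is the tangent bundle of $Y_0^\circ$
along $y_1$ over $B-\Sigma^+$.

For a point $y'$ of $Y$ over an $A_\Sigma$-algebra $A_\Sigma[\eps]/\eps^j$, define
its \emph{germ} at $b\in\Sigma$ to be its image over $F_b[\eps]/\eps^j$, and its germ
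at $\infty$ to be $t^e\cdot y'$. We claim that the following hold for all
$b\in\Sigma^+$ if $M$ is large enough.
\begin{enumerate}
\item[(i)] The germ of $y_1$ at $b$ lies in $G_{b,1}$.
\item[(ii)] Every element of $\mathcal{T}\otimes\cO_b$, regarded as an invariant
vector field and evaluated at the germ of $y_1$, has coordinates in $t^\nu\cO_b$.
\end{enumerate}
To see this, let $\lambda$ generate $\cL$ near $\tau_0(b)$, and write
$z_i|_D=\zeta_i\lambda^{w_i}$. Near $\tau_0(b)$, the functions $\zeta_i$ have poles
only along the fiber. The coordinates of the germ of $y_1$ are
$\zeta_i(\tau)\beta^{w_i}$, where $\beta=\theta(\lambda)$ for $b\in\Sigma$, and
$\beta=t^e\theta(\lambda)$ for $b=\infty$. Set $\beta_0:=\theta_0(\lambda)$ and
$\beta_0:=t^{e_0}\theta_0(\lambda)$ in the two cases. Proposition \ref{comb}(1),(3)
gives
\[
\tau\equiv\tau_0\quad\text{and}\quad\beta/\beta_0\equiv1\pmod{t^M}.
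\]
Hence $\zeta_i(\tau)\beta^{w_i}-\zeta_i(\tau_0)\beta_0^{w_i}$ lies in $t^{M-c}\cO_b$,
where $c$ depends only on $\ord_b\beta_0$, the $w_i$, and the pole orders of the
$\zeta_i$. The same bound holds for the derivatives of the $z_i$ along
$t^M\At(\cL)$. By Lemma \ref{local}(1), any $M\geq\nu+c$ works.

\smallskip
\emph{Step 3: gluing.}
We construct compatible points $y_j\in Y^\circ(A_\Sigma[\eps]/\eps^j)$ for $j\geq1$,
with $s(y_j)=\eps^m$, whose germs lie in $G_{b,j}$ for all $b\in\Sigma^+$. Step 2
provides $y_1$.

Suppose that $y_j$ is given. Since $s$ is smooth on $Y^\circ$, it lifts to a point
$\tilde y$ modulo $\eps^{j+1}$ with $s(\tilde y)=\eps^m$. By Step 1, its germ at $b$
lifts to an element of $G_{b,j+1}$. This element is the germ of
$\tilde y+\eps^j\eta_b$ for a unique $\eta_b\in\mathcal{T}\otimes F_b$. As
$H^1(B,\mathcal{T})=0$, there is $\eta\in H^0(B-\Sigma^+,\mathcal{T})$ with
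\[
\eta-\eta_b\in\mathcal{T}\otimes\cO_b\quad\text{for all }b\in\Sigma^+.
\]
Set $y_{j+1}:=\tilde y+\eps^j\eta$. By (ii), its germ at $b$ is congruent modulo
$t^\nu$ to an element of $G_{b,j+1}$. In particular, it has coordinates in
$\Lambda_{j+1}$, and it satisfies the equations of $Z_b$ because $\Lambda_{j+1}$ has
no $t$-torsion. It also has the required value of $s$. So it lies in $G_{b,j+1}$ by
Lemma \ref{local}(1).

\smallskip
\emph{Step 4: specialization.}
Let $\hat y\in Y(A_\Sigma[[\eps]])$ be the limit of the $y_j$. By the conditions on
the germs, every coefficient of $z_i(\hat y)$ lies in $H^0(B,\cO(ew_i\infty))$. This
space is finite-dimensional, so $\hat y\in Y(A\otimes_kk[[\eps]])$. Thus
$\eps^{-m}\cdot\hat y$ is a point of $Y(A\otimes_kk((\eps)))$ with $s=1$. It is
defined over $A\otimes_kP$ for a finitely generated $k$-subalgebra
$P\subset k((\eps))$. Any homomorphism $P\to k$ gives the desired point.
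\end{proof}

Together with the last sentence of Construction \ref{cone}, this proves our main
technical result.

\begin{thm}\label{sweep}
Let $X$, $D$, and $U$ be as in Theorem \ref{intro.1}. Let $\infty\in B(k)$, let $T$
be a finite set of other points of $B$, and let $(\cX,\cD)$ be a good model over
$A_T$. Then $(\cX-\cD)(A_T)$ and $U(F)$ have the same closure in
$\prod_{b\in T}U(F_b)$. \qed
\end{thm}

\section{Integral points}

We now deduce the statements of the introduction.

\begin{proof}[Proof of Theorem \ref{intro.1}]
Let $(x_b)\in U(\mathbf{A}^S)$ lie in the closure of $U(F)$ for the product topology.
It has a basis of adelic neighborhoods of the form
\[
\prod_{b\in T_0}W_b\times\prod_{b\notin S\cup T_0}(\cX-\cD)(\cO_b),
\]
where $T_0$ is finite and disjoint from $S$, the $W_b$ are open, and $(\cX,\cD)$ is a
good model over $B-(S\cup T_0)$. By assumption, some point of $U(F)$ lies in $W_b$
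for all $b\in T_0$. Choose $\infty\in S$, and apply Theorem \ref{sweep} with
$T:=(S\cup T_0)-\{\infty\}$. We get a rational point in the above neighborhood, which
proves the first claim. The second follows because $U(F_b)$ is open and dense in
$X(F_b)$, and $U(\mathbf{A}^S)$ is dense in $\prod_{b\notin S}U(F_b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro.2}]
By Lemma \ref{teeth}, the variety $X$ is geometrically rationally connected. By
Theorem \ref{intro.1}, it suffices to know weak approximation off $S$ for $X$. In
case (1), it follows from weak approximation for affine space. In case (2), it is the
main theorem of \cite{HT06}. Weak approximation at all places is proved in
\cite{Tian} for smooth cubic hypersurfaces of dimension at least $2$, and in
\cite{TZ} for isotrivial rationally connected varieties. This gives (3) and (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro.3}]
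Take $B=\P^1$, $A=k[t]$, $X=\P^{n-1}$, and $D=\{f=0\}$. Since $d<n$, the hypersurface
$D$ is Fano. Let $T\subset k$ be a finite set containing the zeros of $c$, outside
which $f$ defines a smooth hypersurface. For $b\in T$, write a local solution as
$(t-b)^{a_b}x_b$ with $a_b\geq0$ and $x_b$ primitive. Then
\[
\ord_bf(x_b)=\ord_bc-da_b.
\]
The order of $f$ on a primitive representative is a locally constant function on
$U(F_b)$. By weak approximation for $\P^{n-1}$ and Theorem \ref{sweep}, there is a
primitive vector $x\in k[t]^n$ with $\ord_bf(x)=\ord_bf(x_b)$ for $b\in T$, and
$\ord_bf(x)=0$ for all other $b\in k$. Set $x':=\prod_{b\in T}(t-b)^{a_b}\,x$. Then
$f(x')/c$ has neither zeros nor poles on $\A^1$, so it is a nonzero constant.
Dividing $x'$ by a $d$th root of this constant gives a solution.
\end{proof}

\begin{rmk}
Let $\cU$ be any separated model of $U$ of finite type over $B-\{\infty\}$. If $\cU$
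has one section, then its sections are Zariski dense. Indeed, take a nonempty $T$
outside which $\cU$ comes from a good model, and set $W_b:=\cU(\cO_b)$. Given a dense
open $U'\subset U$, Lemma \ref{general} provides a rational point in the open sets
$W_b\cap U'(F_b)$, and Theorem \ref{sweep} applies.
\end{rmk}

\begin{rmk}\label{sharp}
The bound in Theorem \ref{intro.2}(1) cannot be improved. Let $U_0\subset\P^n_\C$ be
the complement of a smooth hypersurface of degree $d>n$. Suppose that its base change
to $\C(t)$ satisfies strong approximation off $\infty$. Then nonconstant maps
$\A^1\to U_0$ pass through every point. Since $\C$ is uncountable, we get a dominant
generically finite map $\A^1\times W\to U_0$ with $W$ smooth. This is impossible:
$U_0$ has a nonzero $n$-form with logarithmic poles at infinity, while $\A^1\times W$
has none.
\end{rmk}

\begin{quest}\label{question}
Does Theorem \ref{intro.1} hold for every log rationally connected variety? When the
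boundary has several components, the limit in Proposition \ref{limit} may fall into
any of its strata. Step 2 in the proof of Proposition \ref{glue} then breaks down,
because an open stratum need not contain complete rational curves.
\end{quest}

\end{document}
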